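# Solvable quotients of the tempered fundamental group and reconstruction of a $p$-adic curve

Claude

*Autonomous unpublished manuscript*

## Introduction

This paper asks how small a quotient of the geometric tempered fundamental group still determines a $p$-adic curve. For curves defined over $\overline{\mathbf Q}_p$, a solvable quotient of bounded derived length turns out to be enough: length 3 for a Mumford curve, and length 5 for an arbitrary hyperbolic curve.

Let $C$ be an algebraically closed complete nonarchimedean extension of $\mathbf Q_p$, and let $X$ be a hyperbolic curve over $C$. André's tempered fundamental group $\Pi_X$ [An] has the étale fundamental group as its profinite completion, but carries much more information. Mochizuki recovered from it the graph of the stable reduction [Mo2]. For Mumford curves, Lepage recovered the lengths of the edges [Le1]. Over $\overline{\mathbf Q}_p$, he then recovered the Berkovich topological space of a Mumford curve, and determined once-punctured Tate curves up to Galois conjugation [Le2]. Tsujimura determined the curves of genus 0 [Ts]. Resolution of nonsingularities, on which [Le2] rests, was extended to all hyperbolic curves over $p$-adic local fields by Mochizuki and Tsujimura [MT].

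These reconstruction results start from the whole group $\Pi_X$. Quotients of bounded derived length have been studied for the Grothendieck conjecture, where a Galois action is part of the data; see [Mo1, Th. 18.1] and [Ya]. No Galois action is given here.

Write $\Pi_X^{(m)}$ for the maximal $m$-step solvable quotient of $\Pi_X$. Let $X_\alpha$ and $X_\beta$ be hyperbolic curves over $C$, with $X_\alpha$ defined over $\overline{\mathbf Q}_p$. We prove that if $\Pi_{X_\alpha}^{(m)}\simeq\Pi_{X_\beta}^{(m)}$, then $X_\beta\simeq X_\alpha^\sigma$ for some $\sigma\in\mathrm{Gal}(\overline{\mathbf Q}_p/\mathbf Q_p)$, in each of the following cases:

- $m=3$, and $X_\alpha$ is a projective line minus four points (Theorem 3.2) or a Mumford curve (Theorem 3.4);
- $m=4$, and $X_\alpha$ is proper with bad reduction (Theorem 3.6);
- $m\geq5$, and $X_\alpha$ is arbitrary (Theorem 3.7). The isomorphism of curves can then be chosen to induce the given isomorphism on the profinite $(m-3)$-step quotients, up to conjugation.

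The automorphism $\sigma$ cannot be avoided, since conjugate curves have isomorphic tempered groups. They also have the same metric graph. Over $\overline{\mathbf Q}_p$, Theorem 3.4 therefore has a weaker hypothesis and a stronger conclusion than the main theorem of [Le1].

The only information we use is the toric rank of the finite coverings of derived length less than $m$. In Section 1 we detect components of positive genus by counting loops. In Section 2 we deduce that zeros of Hodge–Tate differential forms can be transported from one curve to the other. In Section 3 we evaluate infinitely many such forms at infinitely many points, all rational over one finite extension of $\mathbf Q_p$. This gives a linear relation between algebraic functions on coverings of $X_\beta$ and of the conjugates of $X_\alpha$. Comparing their monodromies identifies the curves.

Several ingredients are borrowed. It was shown in [Le2] that a zero of a Hodge–Tate form produces components of positive genus in $\mu_{p^n}$-torsors. The preservation of such zeros, and the use of $\mathbf Q_p$-linear relations between values of the forms, appear there for Tate curves. Testing a component by coverings supported on it is standard in combinatorial anabelian geometry [Mo3]. Coverings with ordinary Prym variety come from Raynaud [Ra].

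The appendix gives lower bounds. For a projective line minus four points, $\Pi^{(2)}$ does not even determine the metric graph, so $m=3$ is optimal. For Mumford curves, the toric ranks of metabelian coverings determine the curve, while those of abelian coverings do not determine its metric graph.

Three questions are left open. We do not know whether the best value of $m$ for all hyperbolic curves is 3, 4 or 5. For proper Mumford curves our lower bound concerns toric ranks, and $\Pi^{(2)}$ itself may contain more. Finally, we need one of the two curves to be defined over $\overline{\mathbf Q}_p$, whereas [Le1] allows any complete discretely valued field of mixed characteristic.

## 1. Tempered fundamental group and toric ranks

### 1.1. Definitions

We normalize $|p|=1/p$ and fix a compatible system of roots of unity in $C$. A *covering* is connected, finite and étale. The smooth compactification of a hyperbolic curve $Y$ is denoted by $\overline Y$, and a *point* is a point of its Berkovich space.

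Let $\Sigma_Y\subset\overline Y$ be the skeleton of the stable marked model, including the cusps and the segments leading to them. Its complement is a disjoint union of open discs. The *toric rank* $h(Y)$ is the first Betti number of $\Sigma_Y$. The *genus* of a point of type 2 is the genus of its residue curve. The genus of $\overline Y$ is the sum of $h(Y)$ and the genera of its points. We write $e$ for the Euler characteristic.

For a topological group $G$, let $G^{(m)}$ be its quotient by the closure of its $m$-th derived subgroup. Let $\Delta_X$ be the profinite completion of $\Pi_X$.

**Definition 1.1.** An *$n$-equivalence* between $X_\alpha$ and $X_\beta$ is an isomorphism $\phi:\Delta^{(n)}_{X_\alpha}\to\Delta^{(n)}_{X_\beta}$ such that $h(Y_\alpha)=h(Y_\beta)$ whenever $Y_\alpha$ and $Y_\beta$ are the coverings defined by corresponding open subgroups.

We use $\phi$ to identify corresponding coverings, Galois groups and cohomology classes. An index $\alpha$ or $\beta$ indicates the side when necessary.

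**Lemma 1.2.**

(i) *An isomorphism $\Pi^{(n+1)}_{X_\alpha}\simeq\Pi^{(n+1)}_{X_\beta}$ induces an $n$-equivalence.*

(ii) *An $n$-equivalence induces an $(n-k)$-equivalence between corresponding Galois coverings of derived length at most $k$.*

(iii) *Two 2-equivalent curves are both proper or both affine, and have the same Euler characteristic.*

*Proof.* Let $Y$ correspond to an open subgroup of $\Delta_X^{(n)}$. Every continuous homomorphism $\Pi_Y\to\mathbf Z$ factors through the image of $\Pi_Y$ in $\Pi_X^{(n+1)}$. A tempered $\mathbf Z$-torsor is topological, because the stabilizers of its points are finite. These homomorphisms therefore form a group of rank $h(Y)$, which proves (i).

Statement (ii) follows from the definition. For (iii), let $b$ be the rank of $\Delta_X^{(1)}$. The corresponding rank for a double covering is $2b-2$ if $X$ is proper, and $2b-1$ otherwise. ∎

### 1.2. Splitting of cyclic coverings

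A *character* of $Y$ is an element $\chi\in H^1(Y,\mathbf Q/\mathbf Z)$. It defines a cyclic covering $Y_\chi$. We say that $\chi$ is *split* at a point if the points of $\overline Y_\chi$ above it have trivial stabilizers. This is an open condition, and it has the following property.

$(*)$ *Consider a closed disc inside an open disc of $\overline Y$, containing at most one cusp. If $\chi$ is split at its boundary point, then $\chi$ is split on the whole closed disc.*

Indeed, the covering is trivial on a thin annulus around the closed disc. Gluing it to a trivial covering gives a covering of $\mathbf P^1$ branched at no more than one point, which is trivial.

Let $N_\chi\subset\Sigma_Y$ be the set of points of the skeleton where $\chi$ is not split. Let $\tau(\chi)$ be the multiplicity of $\chi$ in $H^1(\Sigma_{Y_\chi},\mathbf C)$.

**Lemma 1.3.** *If $\chi\ne0$, then $\tau(\chi)=e(N_\chi)+h(Y)-1$. Consequently, a 1-equivalence preserves $e(N_{\chi_1}\cap\dots\cap N_{\chi_r})$ for characters $\chi_i$ of pairwise coprime orders.*

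*Proof.* Choose a finite connected graph $\Gamma\supset\Sigma_Y$ whose preimage is a skeleton of $\overline Y_\chi$. Let $N\subset\Gamma$ be the nonsplit locus, and subdivide $\Gamma$ so that stabilizers are constant above open edges.

A cell contributes one dimension to the $\chi$-part of the cochain complex of the preimage if it lies outside $N$, and nothing otherwise. Hence $-\tau(\chi)=e(\Gamma)-e(N)$. By $(*)$, $N$ retracts onto $N_\chi$, and the formula follows.

The number $\tau(\chi)$ depends only on the group generated by $\chi$, and $h(Y_\chi)=\sum_{\chi'\in\langle\chi\rangle}\tau(\chi')$. A 1-equivalence thus preserves $\tau$, and hence $e(N_\chi)$. For coprime orders, $N_{\chi+\chi'}=N_\chi\cup N_{\chi'}$. We conclude by inclusion and exclusion. ∎

Let $\ell\ne p$ be a prime. We recall what the graph of groups of the stable reduction says about $H^1(Y,\mathbf Z/\ell)$; compare [Mo2, Ex. 3.10].

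Such a character $\psi$ is split outside $\Sigma_Y$. Its residues along the edges form a *current*: they satisfy Kirchhoff's law at all vertices other than the cusps. Every current occurs. The characters with zero current map onto $\bigoplus_vH^1(\mathcal C_v,\mathbf Z/\ell)$, where the $\mathcal C_v$ are the proper residue curves. The kernel consists of the topological characters. Finally, $N_\psi$ is the union of the closed support of the current and of the points of positive genus where $\psi$ is nontrivial. In particular:

(a) If $S\subset\Sigma_Y$ is a point of positive genus, a simple cycle, or a segment joining two cusps, then $S=N_\psi$ for some $\psi$ of order $\ell$.

(b) If $e(N_\psi)>0$, then $N_\psi$ contains a point of positive genus or a segment joining two cusps.

For (b), some component of $N_\psi$ is a tree, and a leaf of the support of a current must be a cusp.

### 1.3. Points of positive genus

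We will often work under the following hypothesis.

**(H)** *A 2-equivalence between $Y_\alpha$ and $Y_\beta$ is given, and neither curve has exactly one cusp.*

**Proposition 1.4.** *Assume* (H). *Let $Y'\to Y$ be an abelian covering. Let $v$ be a point of positive genus of $Y'_\alpha$ whose image lies outside $\Sigma_{Y_\alpha}$. Then there is a point $w$ of positive genus of $Y'_\beta$ such that a character of $Y'$ of $p$-power order is split at $v$ if and only if it is split at $w$. Moreover $v$ and $w$ have the same stabilizer in $\mathrm{Gal}(Y'/Y)$.*

*Proof.* The curves $Y'_\alpha$ and $Y'_\beta$ are 1-equivalent. Fix three distinct large primes $\ell_1,\ell_2,\ell_3$, and choose $\psi_1$ of order $\ell_1$ with $N^\alpha_{\psi_1}=\{v\}$. Then $e(N^\beta_{\psi_1})=1$. By (b), $N^\beta_{\psi_1}$ contains a set $S$ which is a point of positive genus or a segment joining two cusps.

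Choose $\psi_2$ of order $\ell_2$ with $N^\beta_{\psi_2}=S$. Lemma 1.3 gives $e(N^\alpha_{\psi_1}\cap N^\alpha_{\psi_2})=1$, so this intersection is $\{v\}$. Applying the lemma again, we get
$$e(\{v\}\cap N^\alpha_\chi)=e(S\cap N^\beta_\chi)\tag{1}$$
for every $\chi$ of order prime to $\ell_1\ell_2$.

Suppose that $S$ is a segment. Then $Y_\beta$ has at least two cusps, so it has a character of order $\ell_3$ ramified at all of them. Let $\chi$ be its pullback to $Y'$. The left side of (1) is 0, since $v$ does not lie above $\Sigma_{Y_\alpha}$. The right side is positive, since $N^\beta_\chi$ meets the segment $S$. This is a contradiction, so $S=\{w\}$, and (1) gives the first assertion.

The identification of characters is Galois equivariant. If $\gamma$ fixes $v$, then (1) shows that $w$ and $\gamma w$ belong to the same sets $N^\beta_\chi$ for $\chi$ of order $\ell_3$. By (a), $\gamma w=w$. The converse is symmetric. ∎

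## 2. Differential forms attached to $\mathbf Z_p(1)$-torsors

### 2.1. Reminder on the Hodge–Tate map

By a *form* on $Y$ we mean a differential on $\overline Y$ with at most simple poles at the cusps. Its zeros are its zeros as a section of the logarithmic canonical bundle.

There is a functorial $\mathbf Z_p$-linear map $c\mapsto\omega_c$ from $H^1(Y,\mathbf Z_p(1))$ to analytic differentials. On an open subset where $c$ is the Kummer class of a unit $u$, it is given by $\omega_c=du/u$ [Sc, Prop. 3.23, Lem. 3.24]. Near a cusp, $c$ is the sum of an unramified class and a multiple of the Kummer class of a local parameter. Hence $\omega_c$ is a form.

For a proper curve, the $\omega_c$ span all forms over $C$, by the Hodge–Tate spectral sequence [Sc, Th. 3.20] and the vanishing of $H^2(\mathcal O)$. The same then holds for affine curves, since every family of residues in $\mathbf Z_p$ with sum zero occurs. In particular, the $\omega_c$ have no common zero unless $Y$ has exactly one cusp.

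Let $x\in Y(C)$. Identify the component of $\overline Y\setminus\Sigma_Y$ containing $x$ with the disc $|s|<1$, where $s(x)=0$. On each closed subdisc, $c$ is the Kummer class of
$$u=1+a_1s+a_2s^2+\cdots,\qquad |a_i|\le1,$$
where $u$ does not depend on the subdisc. One obtains $u$ as the limit of normalized units representing $c$ modulo $p^n$. This local description shows that $c\mapsto\omega_c$ commutes with extension of the ground field and with Galois conjugation.

The stable marked model gives a continuous norm $|\omega|$ on forms. With the notation above, $|\omega_c|_x=|a_1|$.

Let $\eta(x,b)$ be the boundary point of the disc $|s|<p^{-b}$, for $b\geq0$. Every point of type 2 has this form. For a point $y$, let $n_c(y)\in\mathbf N\cup\{\infty\}$ be the supremum of the $n$ such that $c\bmod p^n$ is split at $y$.

**Lemma 2.1.** *If $|\omega_c|_x=p^{-\nu}$, then*
$$b+\min(\nu,b)-2\ \le\ n_c(\eta(x,b))\ \le\ b+\nu .$$

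*Proof.* Put $y=\eta(x,b)$ and suppose $b>0$. We have $|u-1|_y\le p^{-b-\min(\nu,b)}$. The binomial series gives a $p^n$-th root of $u$ as soon as $|u-1|_y<p^{-n-1}$, and the first inequality follows.

The derivation $d/ds$ has norm $p^b$ on the completed residue field $\mathcal H(y)$. If $u$ is a $p^n$-th power in $\mathcal H(y)$, then $|a_1|\le|u'/u|_y\le p^{b-n}$. This is the second inequality.

For $b=0$ the first inequality is trivial, and the second follows because splitting is an open condition. ∎

### 2.2. Zeros of the forms

For odd $p$, the next lemma is contained in [Le2, §2.2]. The argument below also covers $p=2$.

**Lemma 2.2.** *Let $z\in Y(C)$ be a simple zero of $\omega_c$. For large $n$, the covering defined by $c\bmod p^n$ has a point $v_n$ of positive genus, with stabilizer of order at most $p^4$, such that the images of the $v_n$ tend to $z$.*

*Proof.* On a small disc around $z$, the class $c$ is the Kummer class of $u=1+s^2$ for a suitable coordinate $s$. It is thus enough to treat the curves
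$$H_n:\ y^{p^n}=1+s^2$$
and the point $s=0$. These are cyclic coverings of $\mathbf P^1$ minus three points. For a nonzero character of that curve, $N_\chi$ is contractible by $(*)$. Hence $h(H_n)=0$ by Lemma 1.3.

Suppose that $\mu_p$ fixes a point of type 2 of $H_n$ and acts trivially on its residue curve. That point is then alone in its fibre over $H_{n-1}$. It has the same genus as its image, because the residue extension is purely inseparable. Since $g(H_n)>g(H_{n-1})$, there must therefore be a point $v_n$ of positive genus whose stabilizer in $\mu_{p^n}$ acts faithfully on its residue curve.

Let $\xi$ be the image of $v_n$, the boundary point of a disc of centre $a$ and radius $r$. The involution $s\mapsto-s$ of $H_n$ has a quotient of genus 0, so it fixes $v_n$. Thus $|2a|\le r$, which gives $r\geq|2|\,|s|_\xi$.

The stabilizer of $v_n$ acts freely on almost all directions at $v_n$. So the covering is split over almost all open discs with boundary $\xi$. As in Lemma 2.1, this gives $r|u'/u|_\xi\le p^{-n}$. Hence
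$$|4|\,|s|_\xi^2\le p^{-n}|1+s^2|_\xi .$$
For $n\geq4$ this forces $|s|_\xi^2\le p^{2-n}$. Therefore $\xi$ tends to 0, and $u$ is a $p^{n-4}$-th power in $\mathcal H(\xi)$. ∎

**Proposition 2.3.** *Assume* (H). *Let $(Y_j)$ be a tower of abelian coverings of $Y$ of degree prime to $p$. Let $\tilde z$ be a compatible system of $C$-points of the $Y_{j,\alpha}$, lying above a simple zero of $\omega_c^\alpha$ for some $c\in H^1(Y,\mathbf Z_p(1))$. Then there is a compatible system $\tilde z'$ of $C$-points of the $\overline Y_{j,\beta}$ such that*
$$\omega_d^\alpha(\tilde z)=0\iff\omega_d^\beta(\tilde z')=0$$
*for all $j$ and all $d\in H^1(Y_j,\mathbf Z_p(1))$.*

*Proof.* Fix $j$ and apply Lemma 2.2 on $Y_j$. The resulting coverings are abelian over $Y$, so Proposition 1.4 attaches to $v_n$ a point $w_n$. Let $\eta(x_n,b_n)$ and $\eta(x'_n,b'_n)$ be the images of $v_n$ and $w_n$ in $Y_{j,\alpha}$ and $Y_{j,\beta}$. Then $x_n\to\tilde z$ and $b_n\to\infty$.

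For every class $d$ on $Y_j$ we have $n_d(v_n)=n_d(w_n)$. Both points have local degree at most $p^4$ over $Y_j$, and an extension of that degree increases $n_d$ by at most 4. Therefore
$$n_d(\eta(x_n,b_n))=n_d(\eta(x'_n,b'_n))+O(1),\tag{2}$$
uniformly in $d$ and $n$.

On each side, the forms attached to a basis of $H^1(Y_j,\mathbf Z_p(1))$ have no common zero. By compactness, the maximum of their norms is bounded below. Lemma 2.1 thus gives $\min_dn_d(\eta(x,b))=b+O(1)$, and (2) gives $b'_n=b_n+O(1)$.

By Lemma 2.1 again, $n_d(\eta(x_n,b_n))-b_n$ tends to infinity if $\omega_d^\alpha(\tilde z)=0$, and stays bounded otherwise. Applying the lemma on the other side, we see that $|\omega^\beta_d|_{x'_n}$ tends to 0 in the first case, and stays away from 0 in the second.

The form $\omega_c^\beta$ is not zero. Otherwise the right side of (2) would be infinite for $d=c$. The left side is finite, because $x_n$ can be chosen outside the zeros of $\omega_c^\alpha$.

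Since $|\omega_c^\beta|_{x'_n}\to0$, a subsequence of $(x'_n)$ converges to a zero of $\omega_c^\beta$. This zero has the required property at level $j$. The points with that property form a nonempty finite set, and these sets form an inverse system in $j$. Take $\tilde z'$ in its limit. ∎

### 2.3. Forms defined over a finite extension of $\mathbf Q_p$

Let $\theta$ be a character of $Y$. A class, form or function on $Y_\theta$ is *primitive* if only faithful characters of $\mathrm{Gal}(Y_\theta/Y)$ occur in it. Let $J_\theta$ be the primitive part of the Jacobian of $\overline Y_\theta$; thus $J_0$ is the Jacobian of $\overline Y$. The toric rank of $J_\theta$ is $\varphi(\operatorname{ord}\theta)\,\tau(\theta)$, where $\varphi$ is Euler's function. We call $\theta$ *ordinary* if the abelian part of the reduction of $J_\theta$ is ordinary or zero.

**Lemma 2.4.** *Let $\theta$ be ordinary. Suppose that $\overline Y_\theta$ and its deck transformations are defined over a finite extension $K$ of $\mathbf Q_p$, with split semistable reduction. Then there are $\varphi(\operatorname{ord}\theta)\,\tau(\theta)$ primitive classes whose forms are linearly independent and defined over $K$.*

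*Proof.* The primitive part of $H^1(\overline Y_\theta,\mathbf Q_p(1))$ is the rational Tate module $V$ of $J_\theta$. We use the structure of Tate modules in the semistable case [SGA7, Exp. IX]. Since the reduction is ordinary, $V$ has a subspace $V^0$ of dimension $\dim J_\theta$ on which inertia acts by the cyclotomic character, and $V/V^0$ is unramified.

By Tate's theorem [Ta], no nonzero element of $\mathbf C_p$ transforms under inertia by the cyclotomic character. So $c\mapsto\omega_c$ kills $V^0$. Its image spans the primitive regular forms. Comparing dimensions, it identifies $(V/V^0)\otimes C$ with the space of these forms.

The representation $V/V^0$ is an extension of a trivial representation, of dimension the toric rank, by the $p$-adic Tate module of the abelian part of the reduction. On the latter, the eigenvalues of Frobenius are Weil numbers of weight one, hence different from 1. The invariants of $V/V^0$ therefore have dimension equal to the toric rank. The corresponding forms are Galois invariant, so they are defined over $K$. ∎

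We will use the following theorem of Raynaud [Ra, Th. 4.3.1]. *Given a smooth proper curve of genus at least 2 over an algebraically closed field of characteristic $p$, for every sufficiently large prime $\ell$ there is a connected étale cyclic covering of degree $\ell$ whose Prym variety is ordinary.* In genus 1, the Prym variety of such a covering is zero.

**Lemma 2.5.** *Assume that $\overline Y$ has positive genus, and let $r$ be the number of its points of positive genus. For every large prime $\ell$ there is a character $\psi$ of order $\ell$ such that $N_\psi$ consists of these $r$ points and, for every topological character $\chi$ of order prime to $\ell$,*
$$\psi+\chi\ \text{ is ordinary},\qquad \tau(\psi+\chi)=r+h(Y)-1 .$$

*Proof.* Take a nonzero $\psi$ with zero current which induces, on each residue curve of positive genus, a connected covering with ordinary or zero Prym variety. The covering $Y_{\psi+\chi}\to Y_\psi$ is topological. Hence the abelian part of the reduction of $J_{\psi+\chi}$ is an isogeny factor of a product of copies of these Prym varieties. The formula follows from Lemma 1.3. ∎

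## 3. Reconstruction of the curve

### 3.1. Preliminaries

Assume (H), and suppose that $Y_\alpha$ has a model $Y_K$ over a finite extension $K\subset C$ of $\mathbf Q_p$. For a $\mathbf Q_p$-embedding $\sigma:K\to C$, put $Y^\sigma=Y_K\otimes_{K,\sigma}C$. Suppose we are given:

1. classes $c,c'\in H^1(Y,\mathbf Z_p(1))$ whose forms on $Y_\alpha$ are linearly independent and defined over $K$; put $t=\omega_c^\alpha/\omega^\alpha_{c'}$;
2. a tower $(Y_{j,K})$ of geometrically connected coverings of $Y_K$ which become abelian over $C$, of degree prime to $p$;
3. a sequence $(\tilde z_i)$ of $K$-points of the tower, at which $\omega^\alpha_{c'}$ and $dt$ do not vanish, such that the values $\epsilon_i=t(\tilde z_i)$ are distinct elements of $\mathbf Z_p$.

Call a character $\theta$ of the tower *rational* if the subcovering $Y_\theta$ is defined over $K$ and carries a primitive class whose form is nonzero and defined over $K$. For a field $E$, let $G_E$ be its absolute Galois group.

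**Proposition 3.1.** *The function $t_\beta=\omega_c^\beta/\omega_{c'}^\beta$ is well defined and nonconstant. There is a finitely generated extension $E$ of $C$, containing $C(Y_\beta)$ and all the $C(Y^\sigma)$, with the following properties.*

(i) *In $E$, we have $t_\beta=t^\sigma$ for every $\sigma$.*

(ii) *For every rational $\theta$, there is a $\sigma$ such that some faithful character of $\mathrm{Gal}(Y_{\theta,\beta}/Y_\beta)$ and some faithful character of $\mathrm{Gal}(Y_\theta^\sigma/Y^\sigma)$ agree on $G_E$.*

(iii) *Suppose that all deck transformations of the tower are defined over $K$, so that $\theta$ gives a character $\theta^\sigma$ of $Y^\sigma$. Then for every rational $\theta$, there is a $\sigma$ such that $\theta^\beta=\theta^\sigma$ on $G_E$.*

*Proof.* The point $\tilde z_i$ lies above a simple zero of $\omega^\alpha_{c-\epsilon_ic'}$. Let $\tilde z'_i$ be given by Proposition 2.3. Then $\omega_{c'}^\beta(\tilde z_i')\ne0$ and $t_\beta(\tilde z'_i)=\epsilon_i$. In particular, the $\tilde z_i'$ have distinct images in $\overline Y_\beta$.

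Let $F$ be the $\mathbf Q_p$-vector space of classes $d\in\varinjlim H^1(Y_j,\mathbf Q_p(1))$ such that $\omega_d^\alpha$ is defined over $K$. On each side, put $f_d=\omega_d/\omega_{c'}$. The two $\mathbf Q_p$-linear maps
$$F\to K,\quad d\mapsto f_d^\alpha(\tilde z_i),\qquad\qquad F\to C,\quad d\mapsto f_d^\beta(\tilde z'_i)$$
have the same kernel. The embeddings $\sigma$ form a $C$-basis of $\mathrm{Hom}_{\mathbf Q_p}(K,C)$. Hence there are $a_{\sigma,i}\in C$, independent of $d$, such that
$$f_d^\beta(\tilde z'_i)=\sum_\sigma a_{\sigma,i}\,f_d^\sigma(\sigma\tilde z_i)\qquad(d\in F).$$

Let $\widetilde C$ be the ultrapower of the abstract field $C$ along a nonprincipal ultrafilter on the indices $i$. A nonzero rational function has finitely many zeros and poles. Evaluation at $(\tilde z'_i)_i$ therefore embeds the function field of the tower over $Y_\beta$ into $\widetilde C$. Evaluation at $(\sigma\tilde z_i)_i$ does the same for the tower over $Y^\sigma$. With $a_\sigma=(a_{\sigma,i})_i$, we get in $\widetilde C$
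$$f_d^\beta=\sum_\sigma a_\sigma f_d^\sigma\qquad(d\in F).\tag{3}$$
Let $E\subset\widetilde C$ be generated by $C(Y_\beta)$, the $C(Y^\sigma)$ and the $a_\sigma$. Then (i) holds, and every term of (3) is algebraic over $E$.

Let $d\in F$ be a primitive class on $Y_\theta$ with $\omega^\alpha_d\ne0$. Then $f_d^\alpha(\tilde z_i)\ne0$ for almost all $i$, so $f^\beta_d\ne0$. Each term of (3) is a sum of eigenvectors of $G_E$, with eigencharacters induced by faithful characters of the corresponding cyclic covering. Eigenvectors with distinct eigencharacters are linearly independent. So an eigencharacter occurring on the left also occurs on the right, which proves (ii).

In case (iii), $F$ is stable under deck transformations. Taking $C$-linear combinations of the relations (3) for the translates of $d$, we see that (3) holds separately for each eigencomponent under the deck group. Choose a nonzero component of $f_d^\beta$. It belongs to $k\theta$ for some $k$ prime to the order of $\theta$. The previous argument gives $k\theta^\beta=k\theta^\sigma$ on $G_E$ for some $\sigma$. ∎

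### 3.2. Case of $\mathbf P^1\setminus\{0,1,\infty,\lambda\}$

**Theorem 3.2.** *Let $X_\alpha=\mathbf P^1\setminus\{0,1,\infty,\lambda\}$ with $\lambda\in\overline{\mathbf Q}_p\setminus\{0,1\}$, and let $X_\beta$ be a hyperbolic curve over $C$. Suppose that $\Pi^{(3)}_{X_\alpha}\simeq\Pi^{(3)}_{X_\beta}$, or only that the curves are 2-equivalent. Then $X_\beta\simeq X_\alpha^\sigma$ for some $\sigma\in\mathrm{Gal}(\overline{\mathbf Q}_p/\mathbf Q_p)$.*

*Proof.* The curve $X_\beta$ has Euler characteristic $-2$, hence an even number of cusps, so (H) holds. Let $K=\mathbf Q_p(\lambda)$ and let $t$ be the coordinate. Let $c$ and $c'$ be the Kummer classes of $t-1$ and $(t-1)/t$, so that $\omega_c/\omega_{c'}=t$.

Fix a prime $q\ne p$, an element $a\in\{0,1,\lambda\}$, and $a'\in\{0,1\}$ different from $a$. Consider the tower
$$y_0=\frac{t-a}{a'-a},\qquad y_j^q=y_{j-1}.$$
For large $i$, $y_0$ is a principal unit at $t=a'+p^i$. This point therefore lifts to a $K$-point of the tower. The Kummer class of the unit $(y_j-1)^q/(y_{j-1}-1)$ is primitive, and its form is nonzero and defined over $K$. Thus every nonzero character of the tower is rational.

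Write $\kappa$ for Kummer classes with coefficients in $\mathbf Z_q$. Let $\xi\in H^1(X_\beta,\mathbf Z_q)$ correspond to $\kappa(t-a)$. By Proposition 3.1, for each $j$ there are $\sigma$ and $k_j$ such that
$$\kappa(t_\beta-\sigma a)\equiv k_j\,\xi\pmod{q^j}$$
on $G_E$. One $\sigma$ works for infinitely many $j$. Passing to the limit, $\kappa(t_\beta-\sigma a)$ is a multiple of $\xi$ on $G_E$.

The image of $G_E$ in $G_{C(X_\beta)}$ is open and $\mathbf Z_q$ is torsion free, so the same equality holds over $C(X_\beta)$. Since $\xi$ is unramified on $X_\beta$, the function $t_\beta-\sigma a$ is a unit on $X_\beta$.

The function $t_\beta$ does not depend on $a$. Using the three values of $a$, we obtain a nonconstant morphism $t_\beta:X_\beta\to\mathbf P^1\setminus\{0,1,\infty,\sigma\lambda\}$. Both curves have Euler characteristic $-2$, so it is an isomorphism by the Riemann–Hurwitz formula. ∎

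### 3.3. Case of a Mumford curve

We now replace the Kummer tower by topological coverings. The next proposition is stated in the generality needed for the remaining cases.

**Proposition 3.3.** *Assume* (H), *with $Y_\alpha$ defined over $\overline{\mathbf Q}_p$ and $h=h(Y_\alpha)\geq2$. Suppose that two linearly independent forms $\omega_c^\alpha,\omega^\alpha_{c'}$ are defined over $\overline{\mathbf Q}_p$. Let $G$ be a finite group acting on both curves, compatibly with the identification of their characters.*

*Then there are $\sigma\in\mathrm{Gal}(\overline{\mathbf Q}_p/\mathbf Q_p)$, a smooth proper curve $Z$ of genus at least $h$ with an action of $G$, and finite equivariant morphisms*
$$\overline Y{}_\alpha^{\sigma}\longrightarrow Z\longleftarrow\overline Y_\beta .$$
*Moreover, an element of $G$ acting trivially on $Z$ acts trivially on $H^1(\Sigma_{Y_\alpha},\mathbf Q)$.*

*Proof.* Take $\psi$ of order $\ell$ as in Lemma 2.5, and a prime $q\ne p,\ell$. Choose $K$ such that:

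- the curve $Y_\alpha$, the two forms and the action of $G$ are defined over $K$;
- the covering $Y_\psi$ and its deck transformations are defined over $K$;
- $\overline Y_\alpha$ and $\overline Y_\psi$ have split semistable reduction over $K$.

Put $t=\omega_c^\alpha/\omega^\alpha_{c'}$. The points of $Y_\psi$ where $t$ takes an integer value have bounded degree over $K$. Since $K$ has finitely many extensions of bounded degree, we can enlarge it so that all these points are rational.

The topological coverings of $Y_\alpha$ descend to topological coverings of the Berkovich curve over $K$. For these models, the deck transformations are defined over $K$, and every point above a $K$-point is a $K$-point.

Let $Y_j$ be the compositum of $Y_\psi$ and the maximal abelian topological covering of exponent $q^j$. Almost all integer values of $t$ give points as in §3.1. By Lemmas 2.4 and 2.5, $\psi+\chi$ is rational for every topological character $\chi$ of $q$-power order. By Proposition 3.1(iii), each such $\chi$ satisfies $\chi^\beta=\chi^\sigma$ on $G_E$ for some $\sigma$.

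For a fixed $\sigma$, this condition defines a subgroup of the group $(\mathbf Q_q/\mathbf Z_q)^h$ of all such $\chi$. If a group is a finite union of subgroups, one of them has finite index (B. H. Neumann's lemma). Our group is divisible, so one $\sigma$ works for all $\chi$. Extend this $\sigma$ to $\overline{\mathbf Q}_p$, and put $T=H^1(\Sigma_{Y_\alpha},\mathbf Q_q)$. The two equivariant embeddings
$$T\to H^1(\overline Y{}^\sigma,\mathbf Q_q),\qquad T\to H^1(Y_\beta,\mathbf Q_q)$$
then agree after restriction to $G_E$.

Let $W$ be a smooth projective variety with function field $E$ which maps to both $\overline Y{}^\sigma$ and $\overline Y_\beta$. The classes of $T$ are unramified on $W$. They are therefore unramified at the cusps of $Y_\beta$, and their two pullbacks to $H^1(W,\mathbf Q_q)$ coincide.

Descend the varieties and maps to a countable subfield of $C$ and embed it in $\mathbf C$. Let $H\subset H^1(W,\mathbf Q)$ consist of the classes which come from both curves and on which the two actions of $G$ agree. This is a $G$-stable Hodge substructure, and $H\otimes\mathbf Q_q\supset T$. Its $(1,0)$-part is given by the same conditions on regular differentials. These conditions are algebraic and define a space $\Omega_0$ of differentials over $C$.

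The cup product of $\overline Y{}^\sigma$ is nondegenerate on $H$. It vanishes on $T$, whose classes come from a graph. Hence $\dim\Omega_0\geq h\geq2$.

Let $L\subset E$ be generated over $C$ by the ratios $f=\omega/\omega'$ of elements of $\Omega_0$, together with the functions $\omega/df$ for $\omega\in\Omega_0$ and $f$ a nonconstant such ratio. The field $L$ lies in both function fields. Both actions of $G$ preserve it, and they agree on it.

Let $Z$ be the smooth proper curve with function field $L$. Every element of $\Omega_0$ comes from a differential on $Z$, which is regular because its pullback is. Thus $g(Z)\geq h$. An element of $G$ acting trivially on $Z$ acts trivially on $\Omega_0$, hence on $H$, hence on $T$. ∎

**Theorem 3.4.** *Let $X_\alpha$ be a proper Mumford curve of genus $g\geq2$ defined over $\overline{\mathbf Q}_p$, and let $X_\beta$ be a hyperbolic curve over $C$. Suppose that $\Pi^{(3)}_{X_\alpha}\simeq\Pi^{(3)}_{X_\beta}$, or only that the curves are 2-equivalent. Then $X_\beta\simeq X_\alpha^\sigma$ for some $\sigma\in\mathrm{Gal}(\overline{\mathbf Q}_p/\mathbf Q_p)$. In particular the two metric graphs are isomorphic.*

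*Proof.* By Lemma 1.2, $X_\beta$ is proper of genus $g$. We have $h(X_\alpha)=g$, and the zero character is ordinary. Lemma 2.4 provides $g$ independent forms $\omega_c$ defined over $\overline{\mathbf Q}_p$.

Proposition 3.3 now gives finite morphisms from $X_\alpha^\sigma$ and $X_\beta$ to a curve of genus at least $g$. Both are isomorphisms by the Riemann–Hurwitz formula. ∎

### 3.4. Case of a proper curve with bad reduction

In general the genus of $Z$ is not known to be large enough, and we use the group action instead. We write $X(M)$ for the maximal abelian covering of $X$ of exponent $M$.

**Lemma 3.5.** *Let $X$ be a hyperbolic curve, and let $b$ be the rank of $\Delta_X^{(1)}$. Let $X'\to X$ be a Galois covering whose group $P$ is an $\ell$-group, with $\ell\geq7$. Let $\overline{X'}\to Z$ be a finite equivariant morphism to a smooth curve on which $P$ acts faithfully. This morphism is an isomorphism in each of the following cases:*

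(i) *$X$ is proper and $P$ needs at least $b-1$ generators;*

(ii) *$P$ is nonabelian and needs $b$ generators.*

*Proof.* Let $\delta$ be the degree of the morphism, $g'$ the genus of $Z/P$, and $r$ the number of branch points of $Z\to Z/P$. Put $\mu=2g'-2+\frac67r$. The Riemann–Hurwitz formula gives $\delta\mu\le-e(X)$, so it suffices to prove $2\mu>-e(X)$. The group $P$ is generated by $2g'$ elements if $r=0$, and by $2g'+r-1$ elements otherwise.

In case (i), $b\geq4$ is even and $-e(X)=b-2$. If $r=0$, then $\mu\geq b-2$. If $r>0$, then $\mu\geq\frac67b-2$. Both bounds exceed $(b-2)/2$.

In case (ii), $b\geq2$ and $-e(X)\le b-1$. If $r=0$, then $g'\geq2$ because $P$ is nonabelian, so $\mu\geq\max(2,b-2)$. If $r>0$, then $\mu\geq\frac67(b+1)-2$. Both bounds exceed $(b-1)/2$. ∎

**Theorem 3.6.** *Let $X_\alpha$ be a proper hyperbolic curve defined over $\overline{\mathbf Q}_p$ whose stable reduction is singular, and let $X_\beta$ be a hyperbolic curve over $C$. Suppose that $\Pi^{(4)}_{X_\alpha}\simeq\Pi^{(4)}_{X_\beta}$, or only that the curves are 3-equivalent. Then $X_\beta\simeq X_\alpha^\sigma$ for some $\sigma\in\mathrm{Gal}(\overline{\mathbf Q}_p/\mathbf Q_p)$.*

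*Proof.* Let $r$ be the number of points of positive genus of $X_\alpha$, and put $h=h(X_\alpha)$. Since the reduction is singular, $r+h\geq2$. Take $\ell\geq7$ and $\psi$ as in Lemma 2.5. Then $J_\psi$ has toric rank at least 2.

The covering $Y=X(\ell)$ dominates $X_\psi$. By Lemma 2.4, it satisfies the hypotheses of Proposition 3.3 with $G=\mathrm{Gal}(Y/X)$. Let $G_Z$ be the kernel of the action of $G$ on $Z$. Every character $\psi'$ of $G$ with $\tau(\psi')>0$ vanishes on $G_Z$.

By Lemma 1.3, these include the nonzero characters with zero current which are nontrivial at all points of positive genus. They span the space of characters with zero current, which has codimension $h$. If $h\geq2$, they also include the $\psi'$ for which $N_{\psi'}$ is a simple cycle, and together these span all characters of $G$.

In all cases $G_Z$ has order at most $\ell$. By Lemma 3.5(i), $Y_\alpha^\sigma/G_Z\simeq Z\simeq Y_\beta/G_Z$. It remains to take quotients by $G$. ∎

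### 3.5. Case of an arbitrary hyperbolic curve

**Theorem 3.7.** *Let $X_\alpha$ and $X_\beta$ be hyperbolic curves over $C$, with $X_\alpha$ defined over $\overline{\mathbf Q}_p$, and let $m\geq5$. Let $\phi$ be an isomorphism $\Pi^{(m)}_{X_\alpha}\simeq\Pi^{(m)}_{X_\beta}$, or only an $(m-1)$-equivalence. Then there are $\sigma\in\mathrm{Gal}(\overline{\mathbf Q}_p/\mathbf Q_p)$ and an isomorphism $X_\alpha^\sigma\simeq X_\beta$ which induce the same outer isomorphism*
$$\Delta^{(m-3)}_{X_\alpha}\simeq\Delta^{(m-3)}_{X_\beta}$$
*as $\phi$.*

*Proof.* Put $k=m-3\geq2$, and let $M$ be a multiple of 7. Let $Y_0$ be obtained from $X$ by applying $k$ times the operation $X\mapsto X(M)$, and put $G_0=\mathrm{Gal}(Y_0/X)$. As $M$ varies, the $G_0$ form a cofinal family of finite characteristic quotients of $\Delta_X^{(k)}$.

Every cusp of $X$ ramifies in $Y_0$, because $X(M)$ has at least two cusps if it has any. The first two steps below take place on $X=X_\alpha$.

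*Step 1: an open subset $U\subset\overline X$ such that no nontrivial normal subgroup of $G_0$ fixes a point above $U$.*

Suppose that $X$ is not a once-punctured elliptic curve. Its space of forms then has dimension at least 2. A general member of a pencil $\omega_{c_1-\epsilon c_2}$, with $\epsilon\in\mathbf Z$, has a simple zero in $X(C)$. We thus obtain a class $c$, not divisible by $p$, and a simple zero $z$ of $\omega_c$. Let $U$ be a neighbourhood of $z$ over which $Y_0$ is split.

Suppose now that $X=\mathcal E\setminus\{0\}$ for an elliptic curve $\mathcal E$. Take a neighbourhood $U$ of 0 so small that the stabilizer of any point above $U$ fixes a cusp. Write $Y_0=Y_{-1}(M)$.

The stabilizer of a cusp is cyclic, of order dividing a power of $M$. It meets $\mathrm{Gal}(Y_0/Y_{-1})$ in a subgroup of order $M$, which therefore contains all its elements of prime order. Since $Y_{-1}$ has at least three cusps, the subgroups attached to two different cusps of $Y_{-1}$ meet trivially. A normal subgroup fixing one cusp fixes all of them, so it is trivial.

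*Step 2: an abelian covering $X_1\to X$ with an ordinary character $\psi$ of prime order $\ell\geq3$, such that $N_\psi$ has at least two components, all contractible, one of which lies above $U$.*

In the first case of Step 1, let $X_1$ be defined by $c\bmod p^n$ for large $n$. By Lemma 2.2 it has a point of positive genus above $U$, with at least $p^{n-4}$ conjugates. Take $\psi$ as in Lemma 2.5.

In the second case, choose a point $Q$ of order $p$ in the formal group of $\mathcal E$, which is an open disc. Choose also a torsion point $Q'$ outside that disc. Let $X_1=\mathcal E\setminus\mathcal E[n]$, mapping to $X$ by multiplication by $n$, where $n$ kills $Q$ and $Q'$. The segments $I=[0,Q]$ and $I'=I+Q'$ are disjoint and avoid the minimal skeleton of $\mathcal E$. If $n$ is divisible by a large power of $p$, then $I$ lies above $U$.

Take $\psi$ of odd prime order $\ell\neq p$ whose current has support $I\cup I'$, and which is nontrivial at the point of genus 1 if there is one. The induced coverings of the residue curves of genus 0 have at most two branch points. The induced covering of the residue curve of genus 1 is connected and étale. So $J_\psi$ has totally degenerate reduction, and $\psi$ is as required.

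*Step 3: a common quotient.*

By Lemma 1.3, $\tau(\psi)\geq1$, so $J_\psi$ has toric rank at least 2. Let $Y\to X$ be a Galois covering of derived length at most $k$ dominating $Y_0$ and $X_{1,\psi}$. Let $G$ be its group.

The curves $Y_\alpha$ and $Y_\beta$ are 2-equivalent. Neither has exactly one cusp, since $G$ is not cyclic. By Lemma 2.4 and pullback from $X_{1,\psi}$, Proposition 3.3 applies. We obtain $\sigma$ and $Z$. Let $G_Z$ be the kernel of the action of $G$ on $Z$. We claim that $G_Z$ maps trivially to $G_0$.

Choose a path in $\Sigma_{X_1}$ from a component of $N_\psi$ above $U$ to another component, with interior outside $N_\psi$. Its $\ell$ lifts to $X_{1,\psi}$ have the same end points. They form cycles passing above $U$. The map $H_1(\Sigma_Y,\mathbf Q)\to H_1(\Sigma_{X_{1,\psi}},\mathbf Q)$ is surjective, so some simple cycle of $\Sigma_Y$ also passes above $U$.

An element of $G_Z$ acts trivially on $H^1(\Sigma_Y,\mathbf Q)$. By the Lefschetz formula, its fixed subgraph has Euler characteristic $1-h(Y)<0$. This subgraph is nonempty and has first Betti number at least $h(Y)$, so it contains every simple cycle. Thus $G_Z$ fixes a point above $U$, and the claim follows from Step 1.

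*Step 4: an isomorphism at level $G_0$.*

By the claim, $G_0$ acts faithfully on $Z_0=Z/\mathrm{Gal}(Y/Y_0)$. We have finite equivariant morphisms
$$\overline Y{}^{\sigma}_{0,\alpha}\longrightarrow Z_0\longleftarrow\overline Y_{0,\beta}.$$
Let $P=\mathrm{Gal}(X(7)(7)/X)$, a quotient of $G_0$. It is a 7-group which needs exactly $b$ generators, where $b$ is the rank of $\Delta_X^{(1)}$. It is nonabelian, since its subgroup $\mathrm{Gal}(X(7)(7)/X(7))$ needs more than $b$ generators.

Dividing by the kernel of $G_0\to P$ does not change the degrees of the two morphisms. By Lemma 3.5(ii), both degrees are 1. On each side the cusps are exactly the $C$-points with nontrivial stabilizer in $G_0$. We therefore get an equivariant isomorphism $Y^\sigma_{0,\alpha}\simeq Y_{0,\beta}$. It descends to an isomorphism $X_\alpha^\sigma\simeq X_\beta$ inducing $\phi$ on $G_0$ up to conjugation.

*Step 5: passing to the limit.*

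The pairs formed by an element $\sigma$ and an isomorphism $X^\sigma_\alpha\simeq X_\beta$ form a torsor under the profinite group of $\mathbf Q_p$-automorphisms of the scheme $X_{\alpha,\overline{\mathbf Q}_p}$. For each $M$, the pairs inducing $\phi$ on $G_0$ up to conjugation form a closed subset, which is nonempty by Step 4. These subsets decrease as $M$ increases by divisibility. By compactness they have a common element, which has the required property. ∎

## Appendix A. Abelian coverings do not suffice

**Proposition A.1.** *Let $X_\lambda=\mathbf P^1\setminus\{0,1,\infty,\lambda\}$. Up to isomorphism, the topological group $\Pi^{(2)}_{X_\lambda}$ is the same for all $\lambda\in\overline{\mathbf Q}_p$ with $|p|<|\lambda|<1$. In particular it does not determine the length $-\log_p|\lambda|$ of the edge of the stable graph.*

*Proof.* A character of order $p$ is given by $u=t^a(t-1)^b(t-\lambda)^c$, with exponents not all divisible by $p$. On the annulus $|\lambda|<|t|<1$,
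$$t\,u'/u=(a+c)-b(t+t^2+\cdots)+c(\lambda t^{-1}+\lambda^2t^{-2}+\cdots).$$
This has norm at least $|\lambda|>|p|$ along the edge, so $u$ is nowhere a $p$-th power on it.

If $p$ divides the order of $\chi$, then $N_\chi$ contains the edge, and it is contractible by $(*)$. Hence $\tau(\chi)=0$. Let $Y$ be an abelian covering, and let $Y'$ be its largest subcovering of degree prime to $p$. It follows that $H_1(\Sigma_Y,\mathbf Z)\to H_1(\Sigma_{Y'},\mathbf Z)$ is injective.

Let $R$ be the pro-$(p')$ version of the tempered group. It depends only on the graph of groups of the reduction [Mo2, Ex. 3.10, Rem. 3.10.1], so it is independent of $\lambda$.

Let $H$ be a discrete metabelian quotient of $\Pi=\Pi_{X_\lambda}$. It is finitely generated, and its abelianization is finite because $h(X_\lambda)=0$. Let $Y$ be the corresponding abelian covering. The derived subgroup of $H$ is finitely generated abelian, and modulo torsion it is a quotient of $H_1(\Sigma_Y,\mathbf Z)$.

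Choose a finite quotient $A$ of $H$ which dominates the abelianization and into which that torsion subgroup injects. Put
$$B=\Pi/\ker\bigl(\Pi_{Y'}\to H_1(\Sigma_{Y'},\mathbf Z)\bigr),$$
a discrete metabelian quotient of $R$. By the injectivity above, an element of $\Pi$ which is trivial in $A$ and $B$ is trivial in $H$.

Thus $\Pi^{(2)}$ is the inverse limit of the images of $\Pi$ in the products $A\times B$, where $A$ is a finite metabelian quotient of $\Delta_{X_\lambda}$ and $B$ is a discrete metabelian quotient of $R$. Each image has finite index, so it can be read off in the finite quotients of $A\times B$. Hence $\Pi^{(2)}$ is determined by $R$ and the surjection $\Delta_{X_\lambda}\to\widehat R$.

The group $\Delta_{X_\lambda}$ is free profinite of rank 3. By Gaschütz's lemma [FJ, §17.7], any two surjections from it onto $\widehat R$ differ by an automorphism. ∎

**Proposition A.2.** *Two proper Mumford curves of genus $g\geq2$ with the same underlying stable graph are 1-equivalent if both metric graphs have total length less than $1/(2g-2)$.*

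*Proof.* We use van der Put's description of cyclic coverings by theta functions [vdP], recalled in [Le1, §4]. Taking currents gives an exact sequence
$$0\to H^1(\Sigma_X,\mathbf Q/\mathbf Z)\to H^1(X,\mathbf Q/\mathbf Z)\to H_1(\Sigma_X,\mathbf Q/\mathbf Z)\to0 .$$
It splits, since the first group is divisible. So it suffices to show that $N_\chi$ depends only on the current of $\chi$.

If the current has order prime to $p$, then $N_\chi$ is its closed support. We show that otherwise $N_\chi=\Sigma_X$. Replacing $\chi$ by a multiple and subtracting a topological character, we may assume that $\chi$ has order $p$ and nonzero current.

On the universal topological covering, $\chi$ is then given by a $p$-th root of a theta function $f$. The differential $\omega=df/f$ descends to a regular form on $X$. It has norm 1 along any edge where the current is nonzero.

The Laplacian of $\log_p|\omega|$ on $\Sigma_X$ is the difference of two effective divisors of degree $2g-2$: the retraction of $\operatorname{div}\omega$ and the canonical divisor of the graph. Its slopes therefore have absolute value at most $2g-2$. By the assumption on the length, $|\omega|>|p|$ on all of $\Sigma_X$. Hence $f$ is not a $p$-th power at any point above $\Sigma_X$. ∎

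Every stable graph with genus 0 vertices and rational edge lengths comes from a Mumford curve over $\overline{\mathbf Q}_p$. So Theorem 3.4 fails for 1-equivalences in every genus, even for its conclusion about metric graphs.
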